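\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dvol}{dvol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mS}{\mathcal{S}}
\newcommand{\uu}{\underline{u}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[The range of Obata's theorem]{The range of Obata's theorem for fully nonlinear curvatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in all large dimensions, the Hessian quotients $\sigma_k/\sigma_l$ of the Schouten tensor for which a positive Einstein metric is the only kind of admissible metric of constant curvature in its conformal class. This is so precisely when $k\leq2$. In particular, Obata's theorem fails for the $\sigma_3$-curvature. In large even dimensions it fails for every concave curvature function dominated by $\sigma_3$. We also show that, for each $k\geq3$, an Einstein metric need not minimize the normalized total $\sigma_k$-curvature in its conformal class, even up to a factor independent of the dimension. The examples come from Einstein manifolds on which, as the dimension tends to infinity, the $\sigma_k$-curvature becomes the weighted $\sigma_k$-curvature of the cigar soliton.
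\end{abstract}
\maketitle

\section{Introduction}
\label{sec:intro}

The $\sigma_k$-curvature of a Riemannian manifold $(M^n,g)$ is the $k$-th elementary symmetric function of the eigenvalues of its Schouten tensor
\[ A_g=\frac{1}{n-2}\Bigl(\Ric-\frac{R}{2(n-1)}g\Bigr). \]
Viaclovsky~\cite{Viaclovsky2000} proposed it as a fully nonlinear replacement for the scalar curvature, and much of the theory of the Yamabe problem has since been carried over to it. There are Liouville theorems~\cite{LiLi2003}, local estimates~\cite{Chen2005,GuanWang2003}, existence theorems~\cite{ChangGurskyYang2002,GurskyViaclovsky2007,LiLi2003,ShengTrudingerWang2007} and sharp inequalities~\cite{GuanWang2004}. These results concern \emph{$k$-admissible} metrics, meaning those for which $\sigma_1,\dotsc,\sigma_k$ are all positive.

The basic uniqueness result for the Yamabe problem is due to Obata~\cite{Obata1971}: a metric of constant scalar curvature which is conformal to a closed Einstein manifold is itself Einstein. Viaclovsky~\cite{Viaclovsky2000} extended this to all $k$ when the Einstein metric has constant positive sectional curvature. Whether that assumption is needed has been an open question (cf.\ \cite[Section~4]{Viaclovsky2006} and~\cite[Section~1]{Case2014}). The published evidence is affirmative. For $k=2$ the assumption is unnecessary, by work of Gursky and Streets~\cite{GurskyStreets2018} in dimension four and recent work of Wu~\cite{Wu2026} in general. Obata's theorem also holds for the $Q$-curvatures of orders four and six~\cite{LinWu2026,Vetois2024} and for certain combinations of $Q$ and $\sigma_2$~\cite{Case2023}. Constructions of multiple solutions, such as~\cite{DengLuWei2026}, use backgrounds which are not Einstein. We know of no published result which decides the question for any $k\geq3$.

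We answer the question for every $k$, and for every Hessian quotient, in all large dimensions.

\begin{thm}
\label{thm:quotients}
There is an integer $n_0$ such that the following statements are equivalent whenever $n\geq n_0$ and $0\leq l<k\leq n$.
\begin{enumerate}
\item On every closed Einstein $n$-manifold of positive scalar curvature, each $k$-admissible conformal metric with $\sigma_k/\sigma_l$ constant is Einstein.
\item $k\leq2$.
\end{enumerate}
In each dimension $n\geq n_0$, one simply connected Einstein manifold violates \textup{(1)} for all pairs $(k,l)$ with $k\geq3$.
\end{thm}

The manifolds are explicit. For $n$ even they are $S^2$-bundles over complex projective space with the metrics of Page and B\'erard-Bergery~\cite{BerardBergery1982,Page1978,PagePope1987}. For $n$ odd they are products of such bundles with $S^3$.

Neither half of Theorem~\ref{thm:quotients} depends on the polynomial nature of the equation. Put $p_k=\binom{n}{k}^{-1}\sigma_k$. By a \emph{curvature function} we mean a concave elliptic symmetric function $f$, homogeneous of degree one on a cone $\Gamma$; see Definition~\ref{defn:f}. We write $f(g)$ for its value on the eigenvalues of $2g^{-1}A_g$, and call $g$ \emph{admissible} if these lie in $\Gamma$.

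\begin{thm}
\label{thm:general}
\leavevmode
\begin{enumerate}
\item Let $n\geq3$ and let $f$ be a curvature function with $f\geq p_2/p_1$. If $g$ is admissible, is conformal to a closed Einstein manifold of positive scalar curvature, and has $f(g)$ constant, then $g$ is Einstein.
\item Let $\varepsilon>0$. For every sufficiently large even $n$ there is a closed simply connected Einstein manifold $(M^n,g_0)$ of positive scalar curvature with the following property. For each curvature function with $\Gamma\subset\Gamma_3$ and $f\leq p_3^{1/3}$, there is a smooth admissible $g\in[g_0]$ which is not Einstein, has $f(g)$ constant, and satisfies
\begin{equation}
\label{eqn:small}
f(g)\Vol(g)^{2/n}\leq\varepsilon f(g_0)\Vol(g_0)^{2/n}.
\end{equation}
\end{enumerate}
\end{thm}

The first part is a short consequence of two standard integral identities. For $f=p_1$ and $f=p_2^{1/2}$ it is due to Obata and Wu, respectively, and we include it only to make the dichotomy complete. The new content is the second part. Note that $p_2/p_1$ and $p_3^{1/3}$ agree to second order at $(1,\dotsc,1)$. The failure for $\sigma_3$ therefore cannot be read off from the second-order behavior of the equation at an Einstein metric.

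The estimate~\eqref{eqn:small} settles a second question. For $k<n/2$ put
\[ \mS_k(g)=\Vol(g)^{-\frac{n-2k}{n}}\int_M\sigma_k(g^{-1}A_g)\dvol_g . \]
Einstein metrics minimize $\mS_1$ in their conformal class, and the round metric minimizes $\mS_k$ among $k$-admissible conformal metrics~\cite{GuanWang2004}; see~\cite{Wu2026} for sharp inequalities when $k=2$. There is no such sharp Sobolev inequality on general Einstein manifolds when $k\geq3$.

\begin{thm}
\label{thm:sobolev}
Let $k\geq3$ and $\varepsilon>0$. For every sufficiently large $n$ there are a closed Einstein manifold $(M^n,g_0)$ of positive scalar curvature and a $k$-admissible $g\in[g_0]$ of constant $\sigma_k$-curvature such that $\mS_k(g)\leq\varepsilon\,\mS_k(g_0)$.
\end{thm}

Our approach is based on an idea of Case~\cite{Case2014}. He observed that the $\sigma_k$-curvature has a limit as the dimension tends to infinity, in which the many equal eigenvalues of the Schouten tensor merge into a single scalar $\mu_0$ and conformal changes of metric become changes of measure. The limit is the weighted $\sigma_k$-curvature of a manifold with density. Case used it to carry conformal rigidity theorems over to Ricci solitons. We go in the other direction, from a soliton to Einstein manifolds.

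In large dimension, our manifolds look like a round sphere whose two polar caps have been replaced by thin layers modelled on Hamilton's cigar soliton~\cite{Hamilton1988}. In the spherical part, the conformal dilations give approximate solutions of the equation. In a layer, the equation is governed by the weighted polynomial
\[ k!\,\sigma_k^\infty(\mu_0;\mu_1,\mu_2)=\mu_0^{k-2}\bigl(\mu_0^2+k\mu_0(\mu_1+\mu_2)+k(k-1)\mu_1\mu_2\bigr), \]
and $\mu_0$ is small at the tip of the cigar. The factor $\mu_0^{k-2}$ is what separates $k\geq3$ from $k\leq2$. It gives an upper bound for the curvature near the tip which is smaller than the value carried there by a suitable dilation. A fixed point argument turns this mismatch into a nonconstant solution. We have not tried to make $n_0$ small, and the least dimension in which Obata's theorem fails for $\sigma_3$ remains to be found.

The article proceeds as follows. Section~\ref{sec:algebra} compares curvature functions with the weighted elementary symmetric polynomials. Section~\ref{sec:einstein} describes the Einstein manifolds and their limit. Section~\ref{sec:estimates} proves the estimate near the tip and constructs a subsolution away from it. Section~\ref{sec:existence} contains the fixed point argument, and Section~\ref{sec:proofs} proves the three theorems.

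\section{Algebraic preliminaries}
\label{sec:algebra}

In this section we fix our class of equations and prove two estimates for them. Let $\Gamma_k\subset\bR^n$ be the cone on which $\sigma_1,\dotsc,\sigma_k$ are positive.

\begin{defn}
\label{defn:f}
Let $\Gamma$ be an open convex symmetric cone with $\Gamma_n\subset\Gamma\subset\Gamma_1$. A \emph{curvature function} on $\Gamma$ is a symmetric, concave function $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$, homogeneous of degree one, such that $f>0$ and $\partial_if>0$ in $\Gamma$, $f=0$ on $\partial\Gamma$, and $f(1,\dotsc,1)=1$. It is \emph{dominated by $\sigma_j$} if $\Gamma\subset\Gamma_j$ and $f\leq p_j^{1/j}$ on $\Gamma$.
\end{defn}

We use the following standard facts~\cite{CNS1985,Trudinger1995}. Increasing the entries of $\lambda\in\Gamma$ keeps it in $\Gamma$ and increases $f$, and the same is true of symmetric matrices with their usual order. One has $f\leq p_1$ on $\Gamma$ and $f(\lambda)\geq\min_i\lambda_i$ on $\Gamma_n$. Every element of $\Gamma_3$ has at least three positive entries. Finally,
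\[ f_{k,l}:=(p_k/p_l)^{1/(k-l)},\qquad 0\leq l<k\leq n, \]
is a curvature function on $\Gamma_k$. It is the geometric mean of the ratios $p_i/p_{i-1}$ for $l<i\leq k$, and these are nonincreasing in $i$ by Newton's inequalities. Hence $f_{k,l}$ is dominated by $\sigma_j$ for every $j\leq k$, and on $\Gamma_n$ it is at least the harmonic mean $p_n/p_{n-1}$.

The weighted elementary symmetric polynomials are determined by the generating function~\cite[Proposition~2.3]{Case2014}
\[ \sum_{j=0}^\infty\sigma_j^\infty(\mu_0;\mu_1,\dotsc,\mu_d)z^j=e^{\mu_0z}\prod_{i=1}^d(1+\mu_iz). \]
We need only $d=2$. They bound curvature functions independently of the dimension.

\begin{lem}
\label{lem:weighted}
Let $f$ be dominated by $\sigma_j$ with $j\geq2$, and let $\mu_0,\mu>0$. Suppose that $\lambda\in\Gamma$ has two entries which are at most $(n-1)\mu$, and that its other entries are at most $\mu_0$. Then
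\[ f(\lambda)^j\leq j!\,\sigma_j^\infty(\mu_0;\mu,\mu)\leq\mu_0^{j-2}(\mu_0+j\mu)^2 . \]
\end{lem}

\begin{proof}
By monotonicity we may assume that all entries equal their upper bounds. For $\lambda=((n-1)\mu_1,(n-1)\mu_2,\mu_0,\dotsc,\mu_0)$, counting monomials gives
\begin{multline}
\label{eqn:pj}
p_j(\lambda)=\frac{(n-j)(n-j-1)}{n(n-1)}\mu_0^j+\frac{n-j}{n}\,j(\mu_1+\mu_2)\mu_0^{j-1}\\
+\frac{n-1}{n}\,j(j-1)\mu_1\mu_2\mu_0^{j-2}.
\end{multline}
The three fractions lie in $[0,1]$. Replacing each by one gives $j!\,\sigma_j^\infty(\mu_0;\mu_1,\mu_2)$. Now take $\mu_1=\mu_2=\mu$.
\end{proof}

The second estimate says that three entries of bounded size have little effect in large dimension. It is needed only for odd $n$.

\begin{lem}
\label{lem:three}
Fix a compact set $I\subset(0,\infty)$, a number $c\in\bR$ and an integer $k_0$. The following holds for all large $n$. Suppose that $b\in I$, that $n-3$ entries of $\lambda\in\bR^n$ are at least $b$, and that the other three are at least $c$. Then $\lambda\in\Gamma_k$ and $f_{k,l}(\lambda)\geq\frac{10}{11}b$ for all $l<k\leq k_0$. If $c>0$, this holds for all $l<k\leq n$.
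\end{lem}

\begin{proof}
We may assume that $\lambda=(b,\dotsc,b,c,c,c)$. For fixed $j$ we have $p_j(\lambda)\to b^j$ as $n\to\infty$, uniformly for $b\in I$. This proves the first claim. If $c>0$, the harmonic mean of $\lambda$ tends to $b$ uniformly, which proves the second.
\end{proof}

\section{Einstein manifolds of large dimension}
\label{sec:einstein}

From now on we fix a number $\delta\in(0,10^{-6}]$. The phrase ``for large $m$'' means for all $m$ larger than a bound which depends only on $\delta$, unless other parameters are named.

\subsection{The metrics of Page and B\'erard-Bergery}

Write the round metric of $S^{2m+1}$ as $\omega^2+g_{FS}$, where $\omega$ is the Hopf connection form and $g_{FS}$ is the Fubini--Study metric of $\CP^m$. Put $h(x)=\sqrt{1-x^2}$. The metrics below are those of~\cite{BerardBergery1982,Page1978,PagePope1987}; see also~\cite[Chapter~9]{Besse}. We recall their construction because we need their behavior as $m\to\infty$.

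\begin{prop}
\label{prop:page}
For large $m$ there are an integer $1\leq q\leq m$, numbers $\nu,\tau\in(0,1)$, and a smooth even concave function $\Phi$ on $[-\nu,\nu]$ with the following properties.
\begin{enumerate}
\item $0<\Phi\leq h^2$ on $(-\nu,\nu)$, while $\Phi(\nu)=0$ and $\Phi'(\nu)=-2q$.
\item The metric
\begin{equation}
\label{eqn:page}
g_P=\Phi^{-1}dx^2+\Phi\,\omega^2+h^2g_{FS}
\end{equation}
on $(-\nu,\nu)\times S^{2m+1}/\bZ_q$ extends smoothly to an $S^2$-bundle $P$ over $\CP^m$, and $\Ric=(2m+1+\tau)g_P$.
\item As $m\to\infty$, we have $\nu\to\cos\delta$ and $\Phi\to h^2$ in $C^1_{\mathrm{loc}}(-\cos\delta,\cos\delta)$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $J(x)=h^{-2m}\int_0^xh^{2m}$ and $G=xJ$. Since $J'=1+2mxh^{-2}J$, all Taylor coefficients of $J$ at zero are nonnegative. Thus $G$ is even and convex, and $G\geq x^2$. For $\nu\in[\frac12,1)$ define
\[ \tau=\frac{h(\nu)^2}{h(\nu)^2+(2m+2)G(\nu)},\qquad \Phi=(1-\tau)h^2-(2m+2)\tau G . \]
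Then $\Phi$ is even and concave, $\Phi(\nu)=0$, and $0<\Phi\leq h^2$ on $(-\nu,\nu)$. The identity $xG'-G-2mx^2h^{-2}G=x^2$ gives
\begin{equation}
\label{eqn:ode}
x\Phi'-\Phi-2mx^2h^{-2}\Phi+2m+2=\Lambda h^2,\qquad\Lambda:=2m+1+\tau .
\end{equation}

For any positive function $\Phi$, the Ricci tensor of~\eqref{eqn:page} has the eigenvalue
\[ h^{-2}\bigl(x\Phi'-\Phi-2mx^2h^{-2}\Phi+2m+2\bigr) \]
in the directions of $\CP^m$, and the eigenvalue $-\frac12h^{-2m}(h^{2m}\Phi')'+2mh^{-4}\Phi$ in the other two directions. The first equals $\Lambda$ by~\eqref{eqn:ode}. Multiplying~\eqref{eqn:ode} by $h^{2m}$ and differentiating leads to $(h^{2m}\Phi')'=4mh^{2m-4}\Phi-2\Lambda h^{2m}$, so the second equals $\Lambda$ too.

The circle fibers have period $2\pi/q$, so they close up smoothly at $x=\pm\nu$ exactly when $\Phi'(\nu)=-2q$. By~\eqref{eqn:ode},
\[ -\tfrac12\Phi'(\nu)=(m+1)\nu+\frac{(1-\tau)(1-\nu^2)}{2\nu}. \]
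The last summand is continuous in $\nu$ and lies in $[0,1]$. Take $q=\lfloor(m+1)\cos\delta\rfloor$. The intermediate value theorem gives $\nu\in[\frac{q-1}{m+1},\frac{q}{m+1}]$ with $\Phi'(\nu)=-2q$, and then $\nu\to\cos\delta$.

Finally, $\tau\to0$ because $G(\nu)\geq\nu^2$. Moreover,
\begin{equation}
\label{eqn:Phi}
\frac{\Phi(x)}{1-\tau}=h(x)^2-h(\nu)^2\frac{G(x)}{G(\nu)},\qquad 0\leq\frac{G(x)}{G(\nu)}\leq\Bigl(\frac{h(\nu)}{h(x)}\Bigr)^{2m}.
\end{equation}
Hence $\Phi\to h^2$ pointwise on $(-\cos\delta,\cos\delta)$. Concavity improves this to $C^1_{\mathrm{loc}}$ convergence.
\end{proof}

If $n=2m+2$, let $(M^n,g_0)=(P,g_P)$. If $n=2m+5$, let $(M^n,g_0)$ be the product of $(P,g_P)$ with the round three-sphere of Einstein constant $\Lambda$. In both cases $M$ is closed and simply connected, its second Betti number is nonzero, and
\[ 2A_{g_0}=\kappa g_0,\qquad\kappa:=\frac{\Lambda}{n-1}\longrightarrow1\quad\text{as }m\to\infty. \]
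In particular $\kappa\leq\frac32$. The function $x$ is smooth on $M$. Its level sets are the orbits of the isometric action of $U(m+1)$, or of $U(m+1)\times SO(4)$ when $n$ is odd. We call a function \emph{invariant} if it depends only on $x$.

\subsection{Invariant conformal factors}

For $g=e^{-2u}g_0$ we have
\[ 2A_g=\kappa g_0+2\nabla^2u+2\,du\otimes du-|\nabla u|^2g_0 . \]
Given a curvature function $f$, we call $u$ admissible if $g$ is, and we let $F[u]$ be the value of $f$ on the eigenvalues of $2g_0^{-1}A_g$. Thus $F[u+c]=F[u]$ for constants $c$, and the equation $f(g)=1$ reads
\begin{equation}
\label{eqn:main}
F[u]=e^{-2u}.
\end{equation}
If $u$ and $v$ are admissible and $u-v$ has a local minimum at a point, then $F[u]\geq F[v]$ at that point.

Let $r$ be the distance to $\{x=\nu\}$, and let a dot denote $d/dr$. Put $a=\sqrt\Phi$, so that $\dot x=-a$, and set
\[ \xi=\frac{\dot a}{a},\qquad\eta=\frac{\dot h}{h}=\frac{xa}{h^2}. \]
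If $u$ is invariant and $y=\dot u$, then the eigenvalues of $2g_0^{-1}A_g$ are
\begin{equation}
\label{eqn:eigenvalues}
\begin{aligned}
\lambda_1&=\kappa+2\dot y+y^2, &\lambda_2&=\kappa+2\xi y-y^2,\\
\lambda_3&=\kappa+2\eta y-y^2, &\lambda_4&=\kappa-y^2 .
\end{aligned}
\end{equation}
Here $\lambda_1$ and $\lambda_2$ are simple and $\lambda_3$ has multiplicity $2m$. The eigenvalue $\lambda_4$ occurs only for odd $n$, with multiplicity three. In terms of the variable $x$,
\begin{equation}
\label{eqn:inx}
y^2=\Phi(u')^2,\quad\dot y=\Phi u''+\tfrac12\Phi'u',\quad\xi y=\tfrac12\Phi'u',\quad\eta y=-xh^{-2}\Phi u' .
\end{equation}

\subsection{The limiting manifold with density}

This subsection explains the choice of $M$ and is not used in the proofs. That the cigar appears in a large dimension limit of Einstein metrics was observed for black holes in~\cite{EGT2013}.

Put $s=nr$ and $\beta=\cot\delta$. By~\eqref{eqn:Phi}, as $n\to\infty$ the rescaled two-spheres of the bundle converge near $x=\nu$ to the cigar, whose circles have length proportional to $\tanh(\beta s/2)$. The volume of the remaining directions survives as the density $e^{-\phi_0}=\cosh^2(\beta s/2)$. On the cigar, $\Ric+\nabla^2\phi_0=0$ and $R+|\nabla\phi_0|^2=\beta^2$.

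The conformal factor $u=\psi(s)/n$ changes the density to $e^{-\phi}$ with $\phi=\phi_0+\psi$. By~\eqref{eqn:pj} and~\eqref{eqn:eigenvalues},
\[ p_k(\lambda)\longrightarrow2^kk!\,\sigma_k^\infty\Bigl(\tfrac12\bigl(1+\beta^2-R-|\nabla\phi|^2\bigr);\,\Ric+\nabla^2\phi\Bigr). \]
Up to the constant factor, this is the shifted weighted $\sigma_k$-curvature of~\cite[Remark~6.4]{Case2014}. Both arguments naturally have size $\beta^2$, but at the tip the first equals $\frac12$ for every radial $\phi$. One therefore expects $p_k^{1/k}$ to have size at most $\beta^{4/k}$ near the tip, and this is much smaller than $\beta^2$ exactly when $k\geq3$. Proposition~\ref{prop:tip} below is the corresponding statement in finite dimensions.

\section{Estimates}
\label{sec:estimates}

We divide $M$ into a neighborhood of one tip and its complement,
\[ K=\{x\geq x_1\},\qquad U=\{x<x_1\},\qquad x_1=\cos(\delta+\delta^2). \]
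We bound $F$ from above at some point of $K$, and we construct a subsolution on $U$.

\subsection{The estimate near the tip}

We begin with the consequences of admissibility alone.

\begin{lem}
\label{lem:gradient}
Let $\Gamma\subset\Gamma_3$ and let $u\in C^2(M)$ be invariant and admissible. Then
\begin{equation}
\label{eqn:gradient}
|y|\leq|\eta|+\sqrt{\kappa+\eta^2}\leq2|\eta|+2 .
\end{equation}
In particular $|\nabla u|\leq2h(\nu)^{-1}+2$ on $M$. For large $m$, the oscillation of $u$ on $K$ is at most $3\delta$.
\end{lem}

\begin{proof}
At least three eigenvalues are positive, so $\lambda_3>0$ or $\lambda_4>0$. Either inequality implies~\eqref{eqn:gradient}. Since $a\leq h$, we have $|\eta|\leq h(\nu)^{-1}$.

On $K$ we have $\eta\geq0$, so~\eqref{eqn:gradient} bounds the oscillation by
\[ 2\log\frac{h(x_1)}{h(\nu)}+2r(x_1). \]
The quotient tends to $\sin(\delta+\delta^2)/\sin\delta\leq1+\delta$. By concavity, $\Phi(x)\geq\Phi(x_1)\frac{\nu-x}{\nu-x_1}$ on $K$. Therefore
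\[ r(x_1)=\int_{x_1}^\nu\frac{dx}{\sqrt\Phi}\leq\frac{2(\nu-x_1)}{\sqrt{\Phi(x_1)}}\longrightarrow\frac{2(\cos\delta-\cos(\delta+\delta^2))}{\sin(\delta+\delta^2)}\leq2\delta^2 . \]
The claim follows because $2\delta+4\delta^2<3\delta$.
\end{proof}

\begin{prop}
\label{prop:tip}
For large $m$ the following holds. If $f$ is dominated by $\sigma_j$ for some $j\geq3$, and $u\in C^2(M)$ is invariant and admissible, then
\[ \min_KF[u]\leq B_j:=2\bigl(1+9j\delta^{-2}\bigr)^{2/j}. \]
\end{prop}

\begin{proof}
We have $\dot a=-\frac12\Phi'$ and $\ddot a=\frac12\Phi''a\leq0$. At $r=0$ we have $a=0$ and $\dot a=q\leq m$. Hence $a\leq mr$ and $0\leq\xi\leq1/r$ on $K\setminus\{r=0\}$.

Put $r_0=h(\nu)^2/(2m)$. Since $\Phi\leq1$, we have $r(x_1)\geq\nu-x_1$, so $\{r\leq r_0\}\subset K$ for large $m$. On this set $0\leq\eta\leq mr/h(\nu)^2\leq\frac12$. Thus $|y|\leq2$ by~\eqref{eqn:gradient}, and
\[ \lambda_3,\lambda_4\leq\kappa+\eta^2\leq2 . \]
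By the mean value theorem there is an $r\in(r_0/2,r_0)$ at which $\dot y\leq8/r_0$. At this point
\[ \lambda_1\leq6+\frac{16}{r_0},\qquad\lambda_2\leq2+\frac{8}{r_0}. \]
For large $m$ both are at most $17/r_0$, and $17/r_0\leq18\delta^{-2}(n-1)$ because $h(\nu)\to\sin\delta$. Apply Lemma~\ref{lem:weighted} with $\mu_0=2$ and $\mu=18\delta^{-2}$.
\end{proof}

Note that
\begin{equation}
\label{eqn:B}
B_3\leq19\,\delta^{-4/3},\qquad\lim_{j\to\infty}B_j=2 .
\end{equation}

\subsection{A subsolution away from the tip}

The subsolution is a conformal dilation of the round sphere, modified so as to be constant near the other tip. Write $x=\cos\theta$. For $t\in(0,1)$ define on $\overline U$
\[ s=\max\{\pi-2\delta-\theta,0\},\qquad V=\cos^2\frac s2+t^2\sin^2\frac s2,\qquad\uu_t=\log\frac{11V}{10t}. \]
This is an invariant function of class $C^{1}$. For large $m$ it is constant near $\{x=-\nu\}$, and $\uu_t(-\nu)>\uu_t(x_1)$. At $x=x_1$ we have $\cos\frac s2=\sin(\delta+\frac\theta2)\leq2\delta$, so
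\begin{equation}
\label{eqn:value}
e^{2\uu_t(x_1)}\leq\frac{121}{100}\Bigl(t+\frac{4\delta^2}{t}\Bigr)^2 .
\end{equation}

\begin{defn}
We call $\uu_t$ a \emph{subsolution} for $f$ if $F[u](p)\geq e^{-2\uu_t(p)}$ whenever $u\in C^2(M)$ is invariant and admissible and $u-\uu_t$ has a local minimum at $p\in U$.
\end{defn}

\begin{prop}
\label{prop:subsolution}
Fix an integer $k_0$. If $m$ is large in terms of $\delta$ and $k_0$, then $\uu_t$ is a subsolution for $f$ in each of the following cases.
\begin{enumerate}
\item $n$ is even, $t=\delta$, and $f$ is any curvature function.
\item $n$ is odd, $t=\delta$, and $f=f_{k,l}$ with $k\leq k_0$.
\item $n$ is odd, $t=\frac12$, and $f=f_{k,l}$ with $k\leq n$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u-\uu_t$ have a local minimum at $p\in U$. Suppose first that $s(p)=0$. Then $\nabla u=0$ and $\nabla^2u\geq0$ at $p$. This is clear in the interior of $\{s=0\}$. On its boundary it holds because $u$ depends only on $x$, has $u'=0$ there, and is at least $u(p)$ on one side. Hence $F[u](p)\geq\kappa\geq\frac{100}{121}t^2=e^{-2\uu_t(p)}$ for large $m$.

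Where $s>0$ the function $\uu_t$ is smooth, so it suffices to show that it is admissible there and satisfies
\[ F[\uu_t]\geq e^{-2\uu_t}=\frac{100}{121}\frac{t^2}{V^2}. \]
This region lies over the compact interval $[-\cos2\delta,x_1]\subset(-\cos\delta,\cos\delta)$. By~\eqref{eqn:inx} and Proposition~\ref{prop:page}(3), the eigenvalues~\eqref{eqn:eigenvalues} of $\uu_t$ converge uniformly there to those computed with $\Phi=h^2$ and $\kappa=1$. In that case $dr=d\theta$ and $\xi=\eta=\cot\theta$, and
\[ y=-\frac{V_s}{V}\in\Bigl[0,\frac{1-t^2}{2t}\Bigr], \]
where we used $V\geq2t\sin\frac s2\cos\frac s2$. Writing $V=\frac12(1+t^2)+\frac12(1-t^2)\cos s$, we find
\[ V^2+2VV_{ss}-V_s^2=V^2+2VV_s\cot s-V_s^2=t^2 . \]
Since $\cot\theta=-\cot(s+2\delta)\geq-\cot s$ and $y\geq0$, the limiting eigenvalues satisfy
\[ \lambda_1=\frac{t^2}{V^2},\qquad\lambda_2=\lambda_3\geq\frac{t^2}{V^2},\qquad\lambda_4\geq1-\Bigl(\frac{1-t^2}{2t}\Bigr)^2 . \]

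The function $t^2/V^2$ takes values in $[t^2,t^{-2}]$. For large $m$ the actual eigenvalues therefore satisfy $\lambda_1,\lambda_2,\lambda_3\geq b:=\frac{10}{11}t^2/V^2$. They also satisfy $\lambda_4\geq-\delta^{-2}$ if $t=\delta$, and $\lambda_4\geq\frac14$ if $t=\frac12$. In case (1) we conclude from $f\geq\min_i\lambda_i$. In cases (2) and (3) we conclude from Lemma~\ref{lem:three}.
\end{proof}

\section{Existence of nonconstant solutions}
\label{sec:existence}

Here we show that the two estimates of Section~\ref{sec:estimates} produce a solution of~\eqref{eqn:main} as soon as they are mismatched. In this section $M$ and $f$ are fixed, and constants may depend on both.

We need one analytic input. It follows from the second derivative estimate of Chen~\cite[Theorem~1]{Chen2005}, which extends that of Guan and Wang~\cite{GuanWang2003} to general curvature functions.

\begin{thm}
\label{thm:apriori}
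Let $u\in C^4(M)$ be an admissible solution of $F[u]=e^{\alpha u+\psi}$, where $|\alpha|\leq2$ and $\|u\|_{C^0}+\|\psi\|_{C^4}\leq C$. Then $\|u\|_{C^{5,1/2}}\leq C'$, where $C'$ depends only on $(M,g_0)$, $f$ and $C$.
\end{thm}

Indeed, Chen's estimate bounds $|\nabla u|^2+|\nabla^2u|$. Since $F[u]$ is bounded below and $f$ vanishes on $\partial\Gamma$, the eigenvalues then stay in a compact subset of $\Gamma$. The equation is thus uniformly elliptic and concave, and the Evans--Krylov and Schauder estimates apply~\cite[Chapters~6 and~17]{GilbargTrudinger}.

Let $X$ be the Banach space of invariant functions in $C^4(M)$. Equation~\eqref{eqn:main} has no comparison principle, so we first solve an equation which does.

\begin{lem}
\label{lem:T}
For each $w\in X$ there is a unique admissible solution $u=Tw\in X$ of
\[ F[u]=e^{u-3w}. \]
It satisfies $\|Tw\|_{C^0}\leq3\|w\|_{C^0}+|\log\kappa|$. The map $T\colon X\to X$ is continuous and takes bounded sets to relatively compact sets.
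\end{lem}

\begin{proof}
At a maximum of a solution we have $F[u]\leq\kappa$, and at a minimum we have $F[u]\geq\kappa$. This gives the $C^0$ bound. If $u_1$ and $u_2$ are solutions, then $F[u_1]\leq F[u_2]$ at a maximum of $u_1-u_2$, so $u_1\leq u_2$. Hence the solution is unique, and so it is invariant.

For existence, replace $w$ by $\rho w$ with $\rho\in[0,1]$. The constant $\log\kappa$ is a solution for $\rho=0$. The linearized operator is elliptic with negative zeroth order coefficient, so the set of $\rho$ for which there is an admissible solution in $C^{4,1/2}$ is open. It is closed by Theorem~\ref{thm:apriori}. The same theorem gives the compactness of $T$, and continuity follows from compactness and uniqueness.
\end{proof}

\begin{prop}
\label{prop:existence}
Let $m$ be large, let $f$ be dominated by $\sigma_j$ with $j\geq3$, and let $\uu=\uu_t$ be a subsolution for $f$. Suppose that
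\begin{equation}
\label{eqn:gamma}
\gamma:=B_j\,e^{12\delta}e^{2\uu(x_1)}<1 .
\end{equation}
Then~\eqref{eqn:main} has a smooth, nonconstant, invariant, admissible solution $u$, and $e^{-2u}\leq\gamma e^{-2\uu}$ on $\overline U$.
\end{prop}

\begin{proof}
Consider the closed convex set
\[ \mC=\bigl\{w\in X\colon w(x_1)=\uu(x_1),\ \ w\geq\uu\text{ on }U,\ \ |w-\uu(x_1)|\leq3\delta\text{ on }K\bigr\}. \]
Since $\uu$ is a Lipschitz function of $x$, the set $\mC$ contains a smooth function $w_0$: take a steep linear function of $x$ on $U$ and level it off in $K$. For $w\in\mC$ put
\[ c(w)=(Tw)(x_1)-\uu(x_1),\qquad Sw=Tw-c(w). \]

\textit{Step 1: $e^{c(w)}\leq\gamma$.} Write $u=Tw$ and $c=c(w)$. On $K$ we have $u\geq\uu(x_1)+c-3\delta$ by Lemma~\ref{lem:gradient}, and $w\leq\uu(x_1)+3\delta$. Proposition~\ref{prop:tip} then gives
\[ B_j\geq\min_Ke^{u-3w}\geq e^{c-2\uu(x_1)-12\delta}, \]
as claimed. In particular $c<0$.

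\textit{Step 2: $S$ maps $\mC$ to itself.} Suppose that the minimum of $u-\uu$ over $\overline U$ is attained at a point $p\in U$. Since $\uu$ is a subsolution, at $p$ we have
\[ u-3w=\log F[u]\geq-2\uu,\qquad\text{and so}\qquad u-\uu\geq3(w-\uu)\geq0 . \]
This is impossible, because $u-\uu=c<0$ on $\{x=x_1\}$. The minimum is therefore $c$, which means that $Sw\geq\uu$ on $U$. The condition on $K$ follows from Lemma~\ref{lem:gradient}.

\textit{Step 3: an a priori bound.} Suppose that $w\in\mC$ and $w=\rho Sw+(1-\rho)w_0$ for some $\rho\in[0,1]$. The function $Sw$ is invariant and admissible and has a prescribed value at $x_1$, so it is bounded in $C^0$ by Lemma~\ref{lem:gradient}. Hence $w$ is bounded in $C^0$, and so are $u=Tw$ and $c=c(w)$ by Lemma~\ref{lem:T}. Now
\[ F[u]=\exp\bigl((1-3\rho)u+3\rho c-3(1-\rho)w_0\bigr). \]
Theorem~\ref{thm:apriori} bounds $u$ in $C^4$. Thus $\|w-w_0\|_{C^4}<L$ for a constant $L$ independent of $w$ and $\rho$.

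\textit{Step 4: the fixed point.} Let $\Pi$ be the radial retraction of $X$ onto the closed ball of radius $L$ about $w_0$. It preserves $\mC$ by convexity. By Schauder's theorem, $\Pi\circ S$ has a fixed point $w$ in the intersection of $\mC$ with this ball. Then $w=\rho Sw+(1-\rho)w_0$ for some $\rho\in(0,1]$, and $\rho<1$ only if $\|w-w_0\|_{C^4}=L$. Step 3 excludes this, so $w=Sw$.

It follows that $w$ is admissible and $F[w]=e^{c-2w}$, where $c=c(w)$. Thus $u:=w-c/2$ solves~\eqref{eqn:main}, and it is smooth by elliptic regularity. Step 1 gives $e^{-2u}=e^{c}e^{-2w}\leq\gamma e^{-2\uu}$ on $\overline U$. Finally, $u$ is not constant because $w(-\nu)\geq\uu(-\nu)>\uu(x_1)=w(x_1)$.
\end{proof}

\begin{remark}
\label{rk:not_einstein}
The metric $e^{-2u}g_0$ is not Einstein. Indeed, a closed manifold which carries two conformal Einstein metrics that are not constant multiples of each other is a round sphere~\cite{Obata1971}, whereas $b_2(M)\neq0$.
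\end{remark}

\section{Proofs of the main results}
\label{sec:proofs}

\subsection{Solutions of small volume}

We first apply Proposition~\ref{prop:existence} with $t=\delta$.

\begin{prop}
\label{prop:small}
Fix $k_0\geq3$, and let $m$ be large in terms of $\delta$ and $k_0$. Suppose either that $n$ is even and $f$ is dominated by $\sigma_3$, or that $n$ is odd and $f=f_{k,l}$ with $3\leq k\leq k_0$. Then there is a smooth admissible $g\in[g_0]$ which is not Einstein and satisfies $f(g)=1$ and
\[ f(g)\Vol(g)^{2/n}\leq5000\,\delta^{2/3}f(g_0)\Vol(g_0)^{2/n}. \]
\end{prop}

\begin{proof}
By Proposition~\ref{prop:subsolution}, $\uu=\uu_\delta$ is a subsolution. With $j=3$, the estimates~\eqref{eqn:B} and~\eqref{eqn:value} give
\[ \gamma\leq19\,\delta^{-4/3}\cdot e^{12\delta}\cdot\tfrac{121}{4}\delta^2\leq600\,\delta^{2/3}<1 . \]
Let $u$ be given by Proposition~\ref{prop:existence} and put $g=e^{-2u}g_0$. By Remark~\ref{rk:not_einstein}, only the volume estimate remains.

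Where $s>0$ we have $\delta+\frac\theta2\leq\frac\pi2$, and so
\[ V\geq\sin^2\Bigl(\delta+\frac\theta2\Bigr)\geq\sin\delta\sin\frac\theta2\geq\frac12h\sin\delta . \]
Where $s=0$ we have $V=1$. In both cases $he^{-\uu}\leq2$. Hence $h^2e^{-2u}\leq4\gamma$ on $\overline U$. On $K$ we have $h\leq h(x_1)$ and $u\geq u(x_1)-3\delta$. It follows that
\[ h^2e^{-2u}\leq5\gamma\quad\text{and}\quad e^{-2u}\leq6\delta^{-2}\qquad\text{on }M. \]
The push-forward of $\dvol_{g_0}$ under $x$ is a constant multiple of $h^{2m}dx$. Since $n-2m\leq5$ and $h^2\geq\frac34$ on $[-\frac12,\frac12]$, we obtain
\[ \frac{\Vol(g)}{\Vol(g_0)}\leq\frac{2(5\gamma)^m(6\delta^{-2})^{5/2}}{(3/4)^m}\leq2(6\delta^{-2})^{5/2}\bigl(4000\,\delta^{2/3}\bigr)^m . \]
The estimate follows because $2m/n\to1$ and $f(g_0)=\kappa\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}\textup{(2)}]
Choose $\delta$ so that $5000\,\delta^{2/3}\leq\varepsilon$ and apply Proposition~\ref{prop:small}.
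\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sobolev}]
Choose $\delta$ so that $(5000\,\delta^{2/3})^k\leq\varepsilon$, and apply Proposition~\ref{prop:small} with $k_0=k$ and $f=f_{k,0}$. For a metric of constant $\sigma_k$-curvature,
\[ \mS_k(g)=2^{-k}\binom nk\bigl(f(g)\Vol(g)^{2/n}\bigr)^k . \qedhere \]
\end{proof}

\subsection{Rigidity}

The positive half of the dichotomy uses only the contracted Bianchi identity (cf.\ \cite{Case2023,Obata1971,Wu2026}).

\begin{proof}[Proof of Theorem~\ref{thm:general}\textup{(1)}]
Scale $g$ so that $f(g)=1$, and evaluate $p_1$ and $p_2$ on $2g^{-1}A_g$. Then $p_1\geq f=1$ and $p_2\leq fp_1=p_1$.

Write the Einstein metric as $\hat g=\varphi^{-2}g$, scaled so that $2A_{\hat g}=\hat g$. The transformation law for the Schouten tensor gives, with respect to $g$,
\[ 2\nabla^2\varphi=\psi g-2\varphi A_g,\qquad\psi:=\varphi^{-1}\bigl(1+|\nabla\varphi|^2\bigr)>0 . \]
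Both $g$ and $(\tr A_g)g-A_g$ are divergence free. Pairing the last display with each of them and integrating yields
\[ \int_M\psi\dvol_g=\int_M\varphi\,p_1\dvol_g,\qquad\int_M\psi\,p_1\dvol_g=\int_M\varphi\,p_2\dvol_g . \]
Subtracting, we find
\[ 0\leq\int_M\psi\,(p_1-1)\dvol_g=\int_M\varphi\,(p_2-p_1)\dvol_g\leq0 . \]
Thus $p_1=p_2=1$ everywhere. Equality in Newton's inequality $p_2\leq p_1^2$ means that $A_g$ is a multiple of $g$, so $g$ is Einstein.
\end{proof}

\subsection{The Hessian quotients}

It remains to combine these results and to treat large $k$ in odd dimensions.

\begin{proof}[Proof of Theorem~\ref{thm:quotients}]
If $k\leq2$, then $f_{k,l}$ is one of $p_1$, $p_2^{1/2}$ and $p_2/p_1$. Each is at least $p_2/p_1$, so Theorem~\ref{thm:general}(1) applies.

Now let $k\geq3$. Fix $\delta=10^{-6}$, and use~\eqref{eqn:B} to fix $k_0\geq3$ with $B_{k_0}\leq3$. Let $n$ be so large that all the preceding results hold for these values. This condition does not involve $k$ or $l$.

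If $n$ is even or $k\leq k_0$, then Proposition~\ref{prop:small} gives the required metric. Suppose that $n$ is odd and $k>k_0$. Then $f_{k,l}$ is dominated by $\sigma_{k_0}$, and $\uu_{1/2}$ is a subsolution by Proposition~\ref{prop:subsolution}(3). With $j=k_0$, the estimate~\eqref{eqn:value} gives
\[ \gamma\leq3e^{12\delta}\cdot\frac{121}{100}\Bigl(\frac12+8\delta^2\Bigr)^2<1 . \]
Proposition~\ref{prop:existence} and Remark~\ref{rk:not_einstein} now give a $k$-admissible metric in $[g_0]$ which has $\sigma_k/\sigma_l$ constant and is not Einstein.
\end{proof}

\end{document}
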